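\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title{Escape in finite time, Gross stars\\ and an answer to a question of Rubel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Langley proved that, for transcendental entire $f$, the trajectories of $\dot z=f(z)$ which reach infinity in finite time meet a transversal in a set of measure zero. The sets which arise in this way are determined here: they are precisely the $F_\sigma$ sets of measure zero. The proof rests on a characterisation of the stars which occur in the theorem of Gross. It is also shown that every transcendental entire function $f$ has a path to infinity on which both $f$ and $f'$ grow faster than any power of $|z|$. This answers a question of Rubel, previously settled for finite order and for the Eremenko-Lyubich class.
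\end{abstract}

\section{Introduction}

Let $f$ be a transcendental entire function and consider the flow
\begin{equation}\label{flow}
\dot z=f(z).
\end{equation}
A trajectory will be said to escape in finite time if its maximal interval of existence is bounded above, in which case it tends to infinity as $t$ increases to the end-point. Langley showed in \cite{Latraj} that infinitely many trajectories always do this, and in \cite{La} that they are nevertheless few when counted on a transversal. To make this precise, write
\begin{equation}\label{Fdef}
F(z)=\int_{z_0}^z\frac{dw}{f(w)},\quad\hbox{where } f(z_0)\neq0 .
\end{equation}
Call $\delta>0$ admissible if the branch of $F^{-1}$ sending $0$ to $z_0$ continues analytically along the segment $(-i\delta,i\delta)$; all small $\delta$ are admissible. For such $\delta$, denote by $Y_\delta$ the set of $y\in(-\delta,\delta)$ for which the trajectory through $F^{-1}(iy)$ escapes in finite time.

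\begin{thm}[{\cite[Theorem 1.2]{La}}]\label{thmLa}
If $\delta$ is small then $Y_\delta$ has Lebesgue measure $0$.
\end{thm}

It is suggested in \cite{La} that this is probably not sharp. In the other direction, a surface of Volkovyskii \cite{Volk} is used there to produce uncountably many trajectories which escape in finite time. The first result of the present paper identifies the possible sets $Y_\delta$ completely.

\begin{thm}\label{thmflow}
Let $\delta>0$ and $Y\subseteq(-\delta,\delta)$. There exist a transcendental entire function $f$ and a point $z_0$, for which $\delta$ is admissible and $Y_\delta=Y$, if and only if $Y$ is an $F_\sigma$ set of Lebesgue measure $0$.
\end{thm}

Thus $Y_\delta$ is always of the first category, but it may have Hausdorff dimension $1$ in every subinterval of $(-\delta,\delta)$.

Theorem \ref{thmLa} is modelled on the star theorem of Gross \cite{Gross,Nev}. Let $G$ be meromorphic in the plane with a simple zero, and let $\phi$ be the corresponding branch of $G^{-1}$ near $0$. Let $T(\theta)\in(0,+\infty]$ be the supremum of those $r$ for which $\phi$ continues analytically along $[0,re^{i\theta}]$. The domain
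\begin{equation}\label{star}
\Omega=\{re^{i\theta}:\,0\leq r<T(\theta)\}
\end{equation}
will be called a star of $G$, and $E=\{e^{i\theta}:\,T(\theta)<+\infty\}$ its exceptional set. Since $T$ is lower semi-continuous, $E$ is an $F_\sigma$ subset of the unit circle $\T$, and Gross proved that it has measure $0$. Whether more can be said was asked by Kuramochi \cite{Kur} and by Eremenko \cite[Problem 1.32]{HL}. Nagasaka showed in 1977 that every $F_\sigma$ set of measure $0$ occurs if the plane is replaced by a suitable infinitely connected parabolic surface; see the account in \cite[\S1]{Nadi}. For the plane itself, the strongest result appears to be a recent one of Nadi.

\begin{thm}[\cite{Nadi}]\label{thmNadi}
For each $s\in(0,1)$ there is a transcendental entire function with a star whose exceptional set has positive $s$-dimensional Hausdorff measure.
\end{thm}

The next theorem prescribes the exceptional set exactly. It also excludes critical points, which is essential for the application to (\ref{flow}).

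\begin{thm}\label{thmset}
Every non-empty $F_\sigma$ subset of $\T$ of measure $0$ is the exceptional set of a star of a locally univalent transcendental entire function.
\end{thm}

It is in fact possible to describe the stars themselves. Let $\Omega\neq\C$ be a domain which is starlike with respect to $0$, and let $h$ map the unit disc $\Delta$ conformally onto $\Omega$, with $h(0)=0$. Then there is a unique probability measure $\mu$ on $\T$ such that
\begin{equation}\label{herglotz}
\frac{\zeta h'(\zeta)}{h(\zeta)}=\int_\T\frac{\xi+\zeta}{\xi-\zeta}\,d\mu(\xi).
\end{equation}

\begin{thm}\label{thmstar}
For such $\Omega$ the following are equivalent:\\
(a) $\Omega$ is a star of a function meromorphic in the plane;\\
(b) $\Omega$ is a star of a locally univalent transcendental entire function;\\
(c) the support of $\mu$ has logarithmic capacity $0$.
\end{thm}

The proof shares with \cite{Nadi} the use of an auxiliary starlike map which sends a set of capacity $0$ to infinity, a device attributed there to Mori. Arakelian's theorem, which is used in \cite{Nadi}, is replaced by an exact extension result (Lemma \ref{lemext}), and this gives control of all the rays at once.

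The second subject of \cite{La} is a question posed by Rubel in \cite[pp.595-6]{Linear}. Given a transcendental entire function $f$, is there always a single path to infinity along which $f$ and $f'$ both tend to infinity? Two cases are covered by the following results of Langley.

\begin{thm}[\cite{Larubel,La}]\label{thmknown}
Let $f$ be a transcendental entire function which either has finite order or lies in the Eremenko-Lyubich class. Then there is a path $\gamma$ tending to infinity such that
\begin{equation}\label{rr}
\lim_{z\to\infty,\,z\in\gamma}\frac{\log|f^{(m)}(z)|}{\log|z|}=+\infty
\quad\hbox{and}\quad\int_\gamma|f^{(m)}(z)|^{-c}\,|dz|<+\infty
\end{equation}
for all integers $m\geq0$ and all $c>0$.
\end{thm}

For arbitrary transcendental entire $f$, Lewis, Rossi and Weitsman \cite{LRW} obtained (\ref{rr}) for $m=0$. The last theorem answers Rubel's question in full.

\begin{thm}\label{thmrubel}
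Let $f$ be any transcendental entire function. Then there is a path $\gamma$ tending to infinity on which (\ref{rr}) holds for both $m=0$ and $m=1$, and for all $c>0$.
\end{thm}

As in \cite{LRW}, the path is assembled from a sequence of short pieces. The new ingredient is that each piece increases $|f'||f|^\lambda$, with an exponent $\lambda$ chosen afresh so as to decrease $1/\log|f'|+1/\log|f|$. Whether all the higher derivatives can be included on the same path is not decided here.

Theorem \ref{thmstar} is proved in \S\ref{pfstar}, and Theorems \ref{thmset} and \ref{thmflow} are deduced from it in \S\ref{pfset} and \S\ref{pfflow}. The proof of Theorem \ref{thmrubel} occupies \S\ref{pfrubel} and is independent of the earlier sections. Throughout, $D(a,r)$ is the open disc with centre $a$ and radius $r$.

\section{Proof of Theorem \ref{thmstar}}\label{pfstar}

Capacity will mean logarithmic capacity; a countable union of Borel sets of capacity $0$ has capacity $0$. The following classical facts are required. The first three are in \cite[Chapters 2 and 9]{Pom}, and the last is in \cite[Chapter 5]{Ran}.

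(A) Let $g$ be univalent on $\Delta$. A curve in $g(\Delta)$ which ends at a boundary point is the image of a curve ending at a point of $\T$. If $g$ has a finite or infinite limit along a curve ending at $\xi\in\T$, then it has the same radial limit at $\xi$.

(B) (Beurling) A univalent function on $\Delta$ has radial limit $\infty$ at most on a set of capacity $0$.

(C) (Pfluger) If $r_0>0$ is small, and the curves in $\Delta$ joining $|\zeta|=r_0$ to a Borel set $B\subseteq\T$ have infinite extremal length, then $B$ has capacity $0$.

(D) (Evans) A non-empty compact set $A$ of capacity $0$ carries a probability measure $\nu$ such that $\int\log(1/|\xi-\zeta|)\,d\nu(\xi)\to+\infty$ as $\zeta$ tends to any point of $A$.

\medskip
Let $\Omega$, $h$ and $\mu$ be as in (\ref{herglotz}), write $\Omega$ in the form (\ref{star}), and let $S$ be the support of $\mu$. Integration of (\ref{herglotz}) gives
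\begin{equation}\label{hrep}
h(\zeta)=h'(0)\,\zeta\exp\left(-2\int_\T\log(1-\bar\xi\zeta)\,d\mu(\xi)\right).
\end{equation}
Hence $\arg(h(\zeta)/\zeta)$ is bounded, and is the Poisson integral of $\beta(t)-t$, where $\beta$ is non-decreasing, $\beta(t+2\pi)=\beta(t)+2\pi$ and $d\beta(t)=2\pi\,d\mu(e^{it})$. Let $S'$ be obtained from $S$ by deleting the countably many end-points of the arcs of $\T\setminus S$.

\begin{lem}\label{lemends}
Let $\xi=e^{it}\in S'$ and $\theta=\beta(t)$. Then $h^{-1}(re^{i\theta})\to\xi$ as $r\uparrow T(\theta)$. In particular, distinct points of $S'$ give distinct directions $e^{i\theta}$.
\end{lem}
\textit{Proof.} As $r\uparrow T(\theta)$, the curve $h^{-1}(re^{i\theta})$ accumulates only on $\T$. If it accumulates at $e^{is}$, then the Poisson representation shows that $\theta$ lies in $[\beta(s-),\beta(s+)]$ modulo $2\pi$. But if $t<s<t+2\pi$ then both open arcs between $\xi$ and $e^{is}$ have positive $\mu$-measure, because $\xi\in S'$. This gives $\theta<\beta(s-)\leq\beta(s+)<\theta+2\pi$, so the only possible accumulation point is $\xi$.
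\hfill$\Box$
\vspace{.1in}

The next lemma combines Runge approximation by locally univalent functions (compare \cite{PR}) with the principle that two such functions, if close together, differ by a conformal change of variable (compare \cite{EMR}). For the measurable Riemann mapping theorem, see \cite{Ahl}.

\begin{lem}\label{lemext}
Let $Z\subseteq\C$ be closed and starlike with respect to $0$, and let $H$ be analytic and locally univalent on a neighbourhood of $Z$. Then there exist a locally univalent entire function $G$ and a quasiconformal homeomorphism $\chi$ of $\C$, conformal on the interior of $Z$, such that $G\circ\chi=H$ on $Z$.
\end{lem}
\textit{Proof.} Put $Z_n=Z\cup\{|z|\leq n\}$ and $H_0=H$. Locally injective quasiregular maps $H_n$ will be constructed on neighbourhoods of $Z_n$, with maximal dilatation at most $\exp(1-2^{-n})$ and with $H_{n+1}=H_n$ on $Z_n$.

Suppose that $H_n$ is given on the open set $U\supseteq Z_n$. Let $\Psi$ be a quasiconformal homeomorphism of $\C$ whose complex dilatation is that of $H_n$ on $U$, and is $0$ elsewhere. Then $g=H_n\circ\Psi^{-1}$ is analytic and locally univalent on $\Psi(U)$. The compact set $Z^*=Z_n\cap\{|z|\leq n+2\}$ is starlike, so that $P=\Psi(Z^*)$ and its complement are both connected. Hence there are Jordan domains $J$ and $J'$ with $P\subseteq J$ and $\overline J\subseteq J'\subseteq\Psi(U)$. Approximating $\log g'$ by polynomials, and then exponentiating and integrating, gives locally univalent entire functions $g_k$ which tend to $g$ locally uniformly on $J'$.

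Choose $r>0$ such that, for every $z\in\overline J$, the disc $D(z,2r)$ lies in $J'$ and $g$ is univalent on it. By Rouch\'e's theorem, for large $k$ and all $z\in\overline J$, the equation $g_k(w)=g(z)$ has exactly one solution $w=\sigma_k(z)$ in $D(z,r)$. The functions $\sigma_k$ are analytic on $J$ and tend uniformly to the identity. Take a smooth function $\eta$, with compact support in $J$ and equal to $1$ near $P$, and set
$$\tau_k(z)=z+\eta(z)(\sigma_k(z)-z).$$
Then $\tau_k$ tends to the identity in the $C^1$ norm on $\C$. Fix $k$ so large that $\tau_k$ is a diffeomorphism of $\C$ with maximal dilatation at most $\exp(2^{-n-1})$. The map $g_k\circ\tau_k\circ\Psi$ is locally injective and quasiregular on $\C$, and agrees with $H_n$ on a neighbourhood $U'\subseteq U$ of $Z^*$. Define $H_{n+1}$ to be this map on $D(0,n+2)$, and to be $H_n$ on $U'\cup\{z\in U:\,|z|>n+2\}$. The definitions are consistent, and the induction is complete.

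The $H_n$ together define a locally injective quasiregular map of the whole plane which equals $H$ on $Z$. This map factorises as $G\circ\chi$, with $G$ entire and $\chi$ a quasiconformal homeomorphism of $\C$. Evidently $G$ is locally univalent, and so $\chi$ is analytic on the interior of $Z$.
\hfill$\Box$
\vspace{.1in}

\textit{Proof of Theorem \ref{thmstar}.} It is obvious that (b) implies (a). Assume (a), so that the inverse branch $\phi$ is univalent on $\Omega$. If $T(\theta)$ is finite then, as $r\uparrow T(\theta)$, the point $\phi(re^{i\theta})$ tends either to infinity or to a critical point of $G$, and the latter happens for at most countably many $\theta$. By Lemma \ref{lemends} and (A), at all but countably many points of $S$ one of the univalent functions $h$ and $\phi\circ h$ has radial limit $\infty$. Thus (c) follows from (B).

Now assume (c). By (\ref{hrep}), $h$ continues analytically across each arc of $\T\setminus S$, and on such an arc $h\neq0$ and $\arg h$ is constant. Let $A$ be the union of $S$ and the set of zeros of $h'$ on these arcs. Then $A$ is compact and has capacity $0$. With $\nu$ as in (D), put
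$$\psi(\zeta)=\zeta\exp\left(-\int_A\log(1-\bar\xi\zeta)\,d\nu(\xi)\right).$$
This function is analytic near $\overline\Delta\setminus A$, and tends to infinity as $\zeta\to A$. It has the form (\ref{hrep}), with $\mu$ replaced by the average of $\nu$ and normalised Lebesgue measure. Therefore ${\rm Re}\,(\zeta\psi'/\psi)\geq1/2$ on $\overline\Delta\setminus A$, the function $\psi$ is starlike and univalent on $\Delta$, and distinct points of $\T\setminus A$ give values of $\psi$ with distinct arguments modulo $2\pi$. It follows that $\psi$ maps $\overline\Delta\setminus A$ homeomorphically onto the closure $Z$ in $\C$ of $\psi(\Delta)$, and $Z$ is starlike. Since $h'$ and $\psi'$ have no zeros on $\overline\Delta\setminus A$, the function $H=h\circ\psi^{-1}$ continues to be analytic and locally univalent on a neighbourhood of $Z$.

Apply Lemma \ref{lemext} and set $\phi=\chi\circ\psi\circ h^{-1}$. Then $\phi$ is analytic on $\Omega$, and $G(\phi(w))=w$. Let $T(\theta)$ be finite, and suppose that $h^{-1}(re^{i\theta})$ accumulates at some $\xi\in\T\setminus A$ as $r\uparrow T(\theta)$. Then $h(\xi)=T(\theta)e^{i\theta}$, and $h$ maps a small arc of $\T$ about $\xi$ onto a radial segment having $h(\xi)$ as an interior point. This segment lies in $\partial\Omega$, which is impossible because $re^{i\theta}\in\Omega$ for $r<T(\theta)$. Hence $h^{-1}(re^{i\theta})$ accumulates only on $A$, and
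\begin{equation}\label{escape}
\phi(re^{i\theta})\to\infty\quad\hbox{as } r\uparrow T(\theta)<+\infty .
\end{equation}
Thus the star of $\phi$ is exactly $\Omega$. Finally, $\Omega\neq\C$ and (\ref{escape}) show that $G$ has a finite asymptotic value, and so is transcendental. This proves (b).
\hfill$\Box$

\section{Proof of Theorem \ref{thmset}}\label{pfset}

Write the given set as $E=\bigcup_{j\geq1}E_j$, where the $E_j$ are compact, non-empty and of measure $0$. For each $j$ choose non-empty finite sets $P_{j,1}\subseteq P_{j,2}\subseteq\ldots\subseteq E_j$ such that the union $I_{j,n}$ of those components of $\T\setminus P_{j,n}$ which meet $E_j$ has measure at most $4^{-n}$. This is achieved by taking the end-points of sufficiently many of the arcs of $\T\setminus E_j$. The set
$$C_j=\{r\omega:\,\omega\in E_j,\ r\geq j+1\}\cup\bigcup_{n\geq1}\{r\omega:\,\omega\in P_{j,n},\ r\geq j+1-2^{-n}\}$$
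is closed and does not meet $D(0,j)$. Hence $\Omega=\C\setminus\bigcup_jC_j$ is a starlike domain containing $\Delta$, and $T(\theta)$ is finite if and only if $e^{i\theta}\in E$. By Theorem \ref{thmstar} it is enough to show, in the notation of \S\ref{pfstar}, that $S'$ has capacity $0$.

Let $P$ be the union of all the $P_{j,n}$. With each $\xi\in S'$ associate a direction $e^{i\theta}$ as in Lemma \ref{lemends}. Those $\xi$ with $e^{i\theta}\in P$ form a countable set, and those with $e^{i\theta}\notin E$ form a set of capacity $0$, by (A) and (B). Every other $\xi\in S'$ belongs to one of the Borel sets
$$S_j=\{\xi\in S':\,e^{i\theta}\in E_j\setminus P,\ T(\theta)=j+1\}.$$

Fix $j$ and $n$, and let $\xi\in S_j$ and $j+1-2^{-n}<r<j+1$. The component $\alpha$ of $\Omega\cap\{|w|=r\}$ which contains $re^{i\theta}$ is a cross-cut of $\Omega$. It lies in
$$\Pi_n=\{s\omega:\,\omega\in I_{j,n},\ j+1-2^{-n}<s<j+1\},$$
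because $r\omega\notin\Omega$ for $\omega\in P_{j,n}$. Since $\Omega$ is starlike, $\alpha$ separates $\Delta$ in $\Omega$ from the points $se^{i\theta}$ with $r<s<j+1$, whose pre-images under $h$ tend to $\xi$ as $s\uparrow j+1$. Moreover, (A) shows that $\xi$ is not an end-point of the cross-cut $h^{-1}(\alpha)$, since $h$ has radial limit of modulus $j+1$ at $\xi$. Choose $r_0>0$ so small that $|h(\zeta)|<1$ for $|\zeta|\leq r_0$. Then every curve in $\Delta$ from $|\zeta|=r_0$ to $\xi$ must cross $h^{-1}(\alpha)$.

This holds for every $r$ in an interval of length $2^{-n}$. Hence the image under $h$ of any curve joining $|\zeta|=r_0$ to $S_j$ has length at least $2^{-n}$ within $\Pi_n$. The area of $\Pi_n$ is at most $(j+1)8^{-n}$, so these curves have extremal length at least $2^n/(j+1)$. Since $n$ is arbitrary, (C) shows that $S_j$ has capacity $0$, and therefore so has $S'$.
\hfill$\Box$

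\section{Proof of Theorem \ref{thmflow}}\label{pfflow}

The forward time of existence of a trajectory of (\ref{flow}) is a lower semi-continuous function of its initial point. Thus $Y_\delta$ is a union of the relatively closed sets on which this time is at most $1,2,\ldots$, and so is an $F_\sigma$ set. It has measure $0$ by Theorem \ref{thmLa}, applied near each point $F^{-1}(iy)$.

For the converse it may be assumed that $\delta=1$, since multiplying $f$ by a positive constant merely re-scales $F$. Apply Theorem \ref{thmset} to $E=\{e^{iy}:\,y\in Y\}\cup\{-1\}$, and let $G$ and $\phi$ be the resulting functions. Then $f=G/G'$ is entire and vanishes at $\phi(0)$. If $f$ were a polynomial then $G'(z)/G(z)=O(1/|z|)$ as $z\to\infty$, which is impossible since $G$ is transcendental.

Take $r>0$ so small that the star contains $D(0,2r)$, and put $z_0=\phi(r)$. Then (\ref{Fdef}) gives $F=\log(G/r)$ near $z_0$, so that $F^{-1}(iy)=\phi(re^{iy})$ and $\delta=1$ is admissible. The trajectory starting at this point is
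$$z(t)=\phi(re^{t+iy}),\quad 0\leq t<\log(T(y)/r).$$
By (\ref{escape}), it escapes in finite time if and only if $T(y)<+\infty$. For $-1<y<1$ this means that $y\in Y$.
\hfill$\Box$

\section{Proof of Theorem \ref{thmrubel}}\label{pfrubel}

Let $f$ be transcendental entire, and write $u=\log|f'|$ and $v=\log|f|$. If $|z|=r$ and $|f(z)|=M(r,f)$, then $|zf'(z)/f(z)|$ is at least the left derivative of $\log M(r,f)$ with respect to $\log r$, and this exceeds $1$ for large $r$. At such points, therefore,
\begin{equation}\label{maxmod}
v(z)=\log M(r,f),\quad u(z)\geq\log M(r,f)-\log r .
\end{equation}

Given $a$ with $f(a)f'(a)\neq0$, and real numbers $\lambda\geq0$ and $K\geq1$, define
\begin{equation}\label{WX}
W=u-u(a)+\lambda(v-v(a)),\quad X=(1+\lambda)(v-v(a)),\quad
\kappa=(1+\lambda)\left|\frac{f'(a)}{f(a)}\right| ,
\end{equation}
the term involving $v$ being omitted from $W$ if $\lambda=0$. Then $W$ is subharmonic in the plane, and is unbounded above by (\ref{maxmod}). Any local branch of $(f/f(a))^{1+\lambda}$ has modulus $e^X$, and its derivative has modulus $\kappa e^W$. Let $\rho\in(0,+\infty)$ be the radius of the largest disc $D(a,\rho)$ on which $W<K$.

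\begin{lem}\label{lemrho}
(i) If $\lambda>0$ then $\kappa\rho\leq e^{(3+1/\lambda)K}$.\\
(ii) For each $N>0$ there exists $r_N$, depending only on $N$ and $f$, such that $\rho\leq2|a|e^{K/N}$ whenever $|a|\geq r_N$ and $0\leq\lambda\leq16$.
\end{lem}
\textit{Proof.} If $f$ has a zero $z^*\in D(a,\rho)$, then Jensen's formula gives
$$0=W(a)\leq K-\lambda\log\frac\rho{|z^*-a|}.$$
Hence $f$ has no zeros in $D(a,s)$, where $s=\rho e^{-K/\lambda}$. On this disc $(f/f(a))^{1+\lambda}$ has an analytic branch, with derivative bounded by $\kappa e^K$. Thus $X$ is harmonic there, with $X(a)=0$ and $X\leq\log(1+\kappa se^K)$. Since $|\nabla X(a)|=\kappa$, Harnack's inequality shows that $t=\kappa s$ satisfies
$$t\leq2\log(1+te^K)\leq2K+2\sqrt t .$$
This yields $t\leq4K+4\leq e^{3K}$, which proves (i).

For (ii), let $\Lambda(r)$ be the maximum of $u+\lambda v$ on $|z|=r$. This is a convex function of $\log r$, and (\ref{maxmod}) implies that $(\Lambda(r)-\Lambda(1))/\log r\to+\infty$, uniformly for $0\leq\lambda\leq16$. For $|a|\geq r_N$ it follows that
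$$\Lambda(|a|e^{K/N})\geq\Lambda(|a|)+K\geq u(a)+\lambda v(a)+K .$$
Hence $W\geq K$ at some point of the circle $|z|=|a|e^{K/N}$.
\hfill$\Box$
\vspace{.1in}

The main step is to increase $W$ while keeping $u$ and $v$ separately under control.

\begin{prop}\label{propstep}
Suppose that $B\geq0$ and $\kappa\rho\leq e^{BK}$, and put $L=8B+56$. Then there is a path of length at most $1000\rho$, from $a$ to a point $b$ with $W(b)\geq K/2$, on which $|W|\leq LK$ and $|X|\leq LK$.
\end{prop}
\textit{Proof.} Let $R=128\rho$, and let $V$ be the component containing $a$ of
$$\{z\in D(a,R):\,-LK<W(z)<K,\ |X(z)|<LK\}.$$
Neither $f$ nor $f'$ vanishes on $\overline V$, so that $W$ and $X$ are harmonic near $\overline V$. Each point of $\partial V$ lies on a circle or level curve which does not meet $V$, and so $V$ is regular for the Dirichlet problem. Let $\omega$ be harmonic measure for $V$, evaluated at $a$.

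By the maximum principle, the closed set $\{W\geq K\}$ meets every circle $|z-a|=r$ with $r\geq\rho$. Beurling's projection theorem \cite[Chapter III]{GM} therefore gives
\begin{equation}\label{w1}
\omega(\{|z-a|=R,\ W<K\})\leq\frac4\pi\sqrt{\frac\rho R}<\frac18 .
\end{equation}
Next, $\int W\,d\omega=0$ and $W\leq K$ on $\partial V$, so that
\begin{equation}\label{w2}
\int|W|\,d\omega\leq2K .
\end{equation}
The Laplacian of $e^{2X}$ is $4\kappa^2e^{2W}$. Hence $e^{2X}-\kappa^2e^{2K}|z-a|^2$ is superharmonic on $V$, and
$$\int e^{2X}\,d\omega\leq1+\kappa^2e^{2K}R^2\leq1+128^2e^{2(B+1)K}.$$
Since $\int X\,d\omega=0$, Jensen's inequality now delivers
\begin{equation}\label{w3}
\int|X|\,d\omega=2\int X^+\,d\omega\leq\log\int(1+e^{2X})\,d\omega\leq(2B+12)K .
\end{equation}
By (\ref{w2}) and (\ref{w3}), the part of $\partial V$ on which $W=-LK$ or $|X|=LK$ has harmonic measure at most $(2B+14)/L=1/4$. In view of (\ref{w1}), this leaves
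\begin{equation}\label{w4}
\omega(\{W=K\})\geq\frac58 .
\end{equation}

It remains to find a short path. Let $g$ be the Green function of $V$ with pole at $a$, so that $g(z)\leq\log(R/|z-a|)$. For each integer $k\geq0$, the set $\{k<g<k+1\}$ has area at most $\pi R^2e^{-2k}$, and the Dirichlet integral of $g$ over it is $2\pi$. The Cauchy-Schwarz inequality gives
$$\frac1{2\pi}\int_V|\nabla g|\,dx\,dy\leq\frac1{2\pi}\sum_{k=0}^\infty\left(2\pi^2R^2e^{-2k}\right)^{1/2}<2R .$$
For a non-critical value $t>0$ of $g$, let $\omega_t$ be harmonic measure at $a$ for the smoothly bounded domain $V_t=\{g>t\}$. Then $\omega_t\to\omega$ weakly as $t\to0$, and so (\ref{w4}) allows $t$ to be fixed with $\omega_t(\{W>K/2\})\geq1/2$. Let $d(z)$ be the infimum of the lengths of paths in $V$ from $a$ to $z$. Then $d$ is locally Lipschitz, with $d(a)=0$ and $|\nabla d|\leq1$ almost everywhere, and Green's formula yields
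$$\int d(z)\,d\omega_t(z)=-\frac1{2\pi}\int_{V_t}\nabla d\cdot\nabla g\,dx\,dy<2R .$$
Hence there exists $b\in\partial V_t\subseteq V$ with $W(b)>K/2$ and $d(b)\leq4R<1000\rho$.
\hfill$\Box$
\vspace{.1in}

Wherever $u$ and $v$ are both positive, set
$$\Phi=\frac1u+\frac1v,\quad Q=\frac1\Phi,\quad\hbox{so that}\quad Q\leq\min\{u,v\}\leq2Q .$$
Fix the absolute constants $L_1=8\cdot1603+56$ and $\varepsilon=1/(40L_1^2)$. Let $Q^*$ be a large constant, depending only on $f$, and consider a point $a$ with
\begin{equation}\label{good}
p=u(a)>0,\quad q=v(a)>0,\quad Q(a)\geq Q^*,\quad\log|a|\leq Q(a).
\end{equation}
Here $p$, $q$ and $|a|$ are all large when $Q(a)$ is large. In (\ref{WX}) take
$$K=\varepsilon p\geq1,\qquad\lambda=p^2/q^2\ \hbox{ if }q\leq40p,\qquad\lambda=0\ \hbox{ if }q>40p .$$

\begin{lem}\label{lemstep}
If (\ref{good}) holds then there is a path from $a$ to a point $b$, of length $\ell\leq1000\rho$, on which $|u-p|\leq p/2$ and $|v-q|\leq q/2$, and for which
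\begin{equation}\label{drop}
\Phi(b)\leq\Phi(a)-\frac\varepsilon{4p}.
\end{equation}
\end{lem}
\textit{Proof.} Write $x=u-p$ and $y=v-q$. Suppose first that $q\leq40p$. Then $\lambda\geq1/1600$, and Lemma \ref{lemrho}(i) shows that Proposition \ref{propstep} applies with $B=1603$ and $L=L_1$. On the resulting path,
$$|y|\leq\frac{L_1\varepsilon p}{1+\lambda}=\frac{L_1\varepsilon q\sqrt\lambda}{1+\lambda}\leq\frac q2,\qquad
|x|=|W-\lambda y|\leq2L_1\varepsilon p\leq\frac p2 .$$
At $b$ we have $x+\lambda y\geq\varepsilon p/2$, and so
\begin{eqnarray*}
\Phi(b)-\Phi(a)&\leq&-\frac x{p^2}-\frac y{q^2}+\frac{2x^2}{p^3}+\frac{2y^2}{q^3}\\
&\leq&-\frac{x+\lambda y}{p^2}+\frac{8L_1^2\varepsilon^2}p+\frac{2L_1^2\varepsilon^2\lambda^{3/2}}{(1+\lambda)^2p}
\ \leq\ -\frac\varepsilon{2p}+\frac{10L_1^2\varepsilon^2}p\ =\ -\frac\varepsilon{4p}.
\end{eqnarray*}

Now suppose that $q>40p$, so that $\lambda=0$. Lemma \ref{lemrho}(ii), with $N=1$, and (\ref{good}) give
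$$\kappa\rho\leq e^{p-q}\cdot2|a|e^K\leq2e^{3p-q}\leq1 .$$
Thus Proposition \ref{propstep} applies with $B=0$. On the path $|x|$ and $|y|$ are at most $56\varepsilon p\leq p/2\leq q/2$, while $x\geq\varepsilon p/2$ at $b$. Therefore
$$\Phi(b)-\Phi(a)\leq-\frac\varepsilon{3p}+\frac{112\varepsilon p}{q^2}\leq-\frac\varepsilon{3p}+\frac{112\varepsilon}{1600p}\leq-\frac\varepsilon{4p}.$$
\hfill$\Box$
\vspace{.1in}

The length $\ell$ will be compared with the increase in $Q$. If $p\leq4q$ then $\lambda\leq16$ and $Q(a)\geq p/5$, so that (\ref{drop}) and Lemma \ref{lemrho}(ii) give
\begin{equation}\label{long}
Q(b)-Q(a)\geq Q(a)^2\frac\varepsilon{4p}\geq\frac K{100},\qquad
\log\left(1+\frac\ell{|a|}\right)\leq8+\frac KN\quad(|a|\geq r_N).
\end{equation}
If $p>4q$ then $\lambda>16$, and Lemma \ref{lemrho}(i) gives $\rho\leq e^{4\varepsilon p+q-p}\leq e^{-p/2}$. Since $p$ is large,
\begin{equation}\label{short}
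\ell\leq1000e^{-p/2}\leq\frac\varepsilon{4p}\leq\Phi(a)-\Phi(b)\leq\frac{Q(b)-Q(a)}{Q(a)^2}.
\end{equation}
Now $K\geq\varepsilon Q(a)$, and $N$ is arbitrary. Hence in both cases, for each $\eta>0$,
\begin{equation}\label{length}
\log\left(1+\frac\ell{|a|}\right)\leq\eta\,(Q(b)-Q(a))
\end{equation}
as soon as $Q(a)$ exceeds a bound depending only on $\eta$ and $f$. It may be assumed that $Q^*$ exceeds this bound for $\eta=1$, and then $b$ again satisfies (\ref{good}).

\medskip
\textit{Proof of Theorem \ref{thmrubel}.} By (\ref{maxmod}), a maximum modulus point $z_0$ on a large circle satisfies (\ref{good}). Repeated use of Lemma \ref{lemstep} therefore produces paths $\gamma_n$ from $z_n$ to $z_{n+1}$, for $n\geq0$, of lengths $\ell_n$. The numbers $Q_n=Q(z_n)$ increase, and the bounds on $u$ and $v$ in the lemma give
\begin{equation}\label{onpath}
Q_{n+1}\leq\frac32Q_n,\qquad\min\{u,v\}\geq\frac{Q_n}2\quad\hbox{on }\gamma_n .
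\end{equation}

The next task is to show that $Q_n\to+\infty$. If $u(z_n)\leq4v(z_n)$ for infinitely many $n$, this follows from (\ref{long}). In the contrary case (\ref{short}) shows that $\sum\ell_n$ converges, so that the $z_n$ are bounded and the $u(z_n)$ are bounded above. But then (\ref{drop}) makes $\Phi(z_n)$ tend to $-\infty$, which is absurd.

Let $\gamma$ consist of $\gamma_0,\gamma_1,\ldots$ in turn. By (\ref{onpath}), $f$ and $f'$ tend to infinity on $\gamma$, and in particular $\gamma$ tends to infinity. Put $s_n=|z_0|+\ell_0+\ldots+\ell_{n-1}$, so that $|z_n|\leq s_n$, and $|z|\leq s_{n+1}$ on $\gamma_n$. Then (\ref{length}) gives
$$\log s_{n+1}-\log s_n=o(Q_{n+1}-Q_n).$$
Summation and (\ref{onpath}) yield $\log s_{n+1}=o(Q_n)$, which proves the first assertion of (\ref{rr}) for $m=0$ and $m=1$. Finally, for these $m$, any $c>0$ and all large $n$,
$$\int_{\gamma_n}|f^{(m)}(z)|^{-c}\,|dz|\leq\ell_ne^{-cQ_n/2}\leq\frac{s_{n+1}-s_n}{s_{n+1}^2}\leq\frac1{s_n}-\frac1{s_{n+1}},$$
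and the second assertion follows on summing over $n$.
\hfill$\Box$

\end{document}
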